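\documentclass[11pt,leqno]{amsart}

\usepackage[letterpaper,hcentering,textwidth=6in,textheight=8.55in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\diam}{diam}

\title[Maximal Markov Type]{Markov Type Does Imply Maximal Markov Type:\\ A Near-Diagonal Lower Bound Suffices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46B85, 60J10; Secondary 30L05, 60E15, 31C20.}
\keywords{Markov type, maximal inequality, reversible Markov chain, near-diagonal lower bound, sub-Gaussian estimate}

\begin{document}

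\begin{abstract}
We show that every metric space of Markov type $p$ has maximal Markov type $p$, which answers a question of Naor, Peres, Schramm, and Sheffield from \emph{Duke Math. J.} (2006). Weak Markov type $p$ already suffices, and so does a near-diagonal lower bound for stationary reversible chains. Each of these conditions yields an inequality of Burkholder--Davis--Gundy type for all moments and, for bounded steps and $p>1$, a sub-Gaussian tail bound. We also show that a graph of edge Markov type $2$ has Markov type $2$. The analytic part of the proof uses a fixed point and an entropy estimate to find a controlled amount of killing under which a near-diagonal lower bound holds from every state. The probabilistic part turns this bound into a good-$\lambda$ inequality by means of the annulus argument of Li and Sun.
\end{abstract}

\maketitle

\section{Introduction and the main results}

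The Markov type of a metric space limits the speed at which a stationary reversible Markov chain can travel in it. Ball \cite{ball92} introduced this notion in order to extend Lipschitz maps. Spaces known to have nontrivial Markov type include the following:
\begin{itemize}
\item Hilbert spaces and uniformly smooth Banach spaces \cite{ball92,npss06}.

\item Trees, hyperbolic groups, and complete simply connected manifolds of pinched negative curvature \cite{npss06}.

\item Alexandrov spaces of nonnegative curvature \cite{ohta09}.

\item Planar graphs, doubling spaces, and spaces of finite Assouad--Nagata dimension \cite{dlp13}.
\end{itemize}
The survey \cite{naor12} describes the role of Markov type in metric geometry.

Markov type controls the position of the chain at one time. Estimates of exit times require control of the whole trajectory, and several works on anomalous diffusion therefore use a maximal form of the inequality \cite{gl22,gh20,lee20}. In 2006, Naor, Peres, Schramm, and Sheffield defined \emph{maximal Markov type} and observed that their martingale method gives it in all their examples. They asked whether it always follows from Markov type \cite[Section~8, Remark~8]{npss06}, and the problem is recorded as open by Gwynne and Hutchcroft \cite{gh20}. Dyadic chaining gives the implication up to a factor $\log t$. A Banach space of Markov type $p>1$ is superreflexive by the recent preprint \cite{openai26}. By \cite{pisier75,npss06} it then has maximal Markov type with some exponent greater than $1$, but this route does not retain the exponent $p$.

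Two weaker notions raise similar questions. The first is \emph{weak Markov type}. It was shown in \cite{npss06} that planar graphs and doubling spaces have weak Markov type $2$, but only Markov type $2-\varepsilon$ was obtained there. Ding, Lee, and Peres \cite{dlp13} removed this loss for spaces that threshold-embed into a suitably smooth Banach space, using martingales in that space. Their proof also gives the maximal inequality \cite{gh20}. The second notion is the \emph{edge Markov type} of a graph, where the chain must cross an edge at each step. Naor and Peres \cite{np08} showed that $\mathbb Z\wr\mathbb Z$ has edge Markov type $p$ for all $p<4/3$ and yet has no nontrivial Enflo type, hence no nontrivial Markov type. Whether such an example exists for $p=2$ was left open; see \cite[Section~4]{naor12}.

We prove here that weak, ordinary, and maximal Markov type coincide in \emph{every} metric space, and that edge Markov type $2$ implies Markov type $2$. The starting point is a recent idea of Li and Sun \cite{ls26}, who derived sub-Gaussian upper bounds for heat kernels from near-diagonal lower bounds.

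Let $(X,d)$ be a metric space and $1\le p<\infty$. A \emph{chain in $X$} is a process $Y_s=f(Z_s)$, where $(Z_s)_{s\ge0}$ is a stationary reversible Markov chain on a finite set $\Omega$ and $f:\Omega\to X$. States of stationary measure zero are discarded. Put $\Delta_s=d(Y_{s-1},Y_s)$ and
\[
D_t=\diam\{Y_0,\dots,Y_t\},\qquad
S_t=\Big(\sum_{s=1}^t\Delta_s^p\Big)^{1/p},\qquad
J_t=\max_{1\le s\le t}\Delta_s,
\]
with $S_0=J_0=0$. Let $b=\max_{x\in\Omega}\E[\Delta_1^p\mid Z_0=x]^{1/p}$. We say that $X$ has maximal Markov type $p$, Markov type $p$, weak Markov type $p$, or a near-diagonal lower bound of order $p$, if there are $K\ge1$ and $0<\delta\le1$ such that the corresponding line below holds for all chains in $X$ and all integers $t\ge1$:
\begin{align}
\E\max_{0\le s\le t}d(Y_0,Y_s)^p&\le K^p\,t\,\E\Delta_1^p,\tag{\ensuremath{MMT_p}}\label{eq:mmt}\\
\E\, d(Y_0,Y_t)^p&\le K^p\,t\,\E\Delta_1^p,\tag{\ensuremath{MT_p}}\label{eq:mt}\\
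\sup_{r>0}r^p\,\PP\big(d(Y_0,Y_t)>r\big)&\le K^p\,t\,\E\Delta_1^p,\tag{\ensuremath{WMT_p}}\label{eq:wmt}\\
\PP\big(d(Y_0,Y_t)\le Kb\,t^{1/p}\big)&\ge\delta.\tag{\ensuremath{NL_p}}\label{eq:nl}
\end{align}
Each line implies the next. In the last step one replaces $K$ by $2K$ and takes $\delta=1/2$.

\begin{theorem}\label{thm:main}
Let $X$ be a metric space satisfying \eqref{eq:nl}. There is a constant $C$, depending only on $\delta$, such that for every chain in $X$, every $t\ge1$, and every $1\le q<\infty$,
\begin{equation}\label{eq:bdg}
\|D_t\|_q\le C\big(Kq^{1-1/p}\|S_t\|_q+q\|J_t\|_q\big).
\end{equation}
Consequently, in every metric space,
\[
\eqref{eq:nl}\iff\eqref{eq:wmt}\iff\eqref{eq:mt}\iff\eqref{eq:mmt}.
\]
The best constant in \eqref{eq:mmt} is at most $Cp$ times the best constant in \eqref{eq:wmt}, with $C$ universal.
\end{theorem}

A connected graph with its path metric has \emph{edge Markov type $2$ with constant $M\ge1$} if $\E\,d(Y_0,Y_t)^2\le M^2t$ for all $t\ge1$ and all chains with $\Delta_1=1$ almost surely.

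\begin{theorem}\label{thm:edge}
A connected graph of edge Markov type $2$ with constant $M$ has maximal Markov type $2$ with constant $CM$, where $C$ is universal.
\end{theorem}

Theorem~\ref{thm:edge} is a metric counterpart of Pisier's theorem that equal-norm type $2$ implies type $2$ (see \cite{james78}). We note three consequences of the two theorems.

First, \eqref{eq:nl} implies
\begin{equation}\label{eq:moments}
\|D_t\|_q\le CKq^{1-1/p}\,t^{1/p}\,\|\Delta_1\|_q,\qquad p\le q<\infty .
\end{equation}
For $t\le q$ this is the triangle inequality. For $t>q$ it follows from \eqref{eq:bdg}, because $\|S_t\|_q\le t^{1/p}\|\Delta_1\|_q$, $\|J_t\|_q\le t^{1/q}\|\Delta_1\|_q$, and $t^{1/q}\le2(t/q)^{1/p}$. Moment bounds of this kind were proved for uniformly smooth normed spaces in \cite[Section~4]{npss06}, where it is noted that the order $\sqrt q$ is optimal for $X=\mathbb R$ and $p=2$. If $p>1$ and $\Delta_1\le1$, then \eqref{eq:moments} and Chebyshev's inequality, optimized in $q$, give
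\[
\PP(D_t>R)\le C\exp\left[-c\left(\frac{R}{Kt^{1/p}}\right)^{p/(p-1)}\right],
\]
with $C,c>0$ depending only on $\delta$ and $p$.

Second, suppose that $X$ threshold-embeds into a metric space $X'$. This means that, for some $A$ and every $r>0$, there is a $1$-Lipschitz map $X\to X'$ sending pairs at distance at least $r$ to pairs at distance at least $r/A$. If $X'$ has Markov type $p$, then $X$ satisfies \eqref{eq:wmt} by Chebyshev's inequality, and hence \eqref{eq:mmt}. Thus the main theorem of \cite{dlp13} holds for every target of Markov type $p$.

Third, Markov type $2$ obeys a Kahane principle in length spaces: if
\[
\|d(Y_0,Y_t)\|_q\le M\sqrt t\,\|\Delta_1\|_q
\]
holds for all chains and one $q\in[2,\infty)$, then it holds for every such $q$, with another constant. Indeed, join distinct points at distance at most $\varepsilon$ by an edge. The resulting graph metric satisfies $d\le\varepsilon d_\varepsilon\le d+\varepsilon$, so it has edge Markov type $2$ with constant $M+1$. Now apply Theorem~\ref{thm:edge}, let $\varepsilon\to0$, and use \eqref{eq:moments}.

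The idea of \cite{ls26} is the following. Suppose that a process, wherever it starts, has a fixed chance of ending near its starting point. Then it has a fixed chance of ending in any annulus that it crosses, so it is unlikely to cross many disjoint annuli. In our setting the hypothesis fails, since \eqref{eq:nl} is only an average over the starting point. For example, the walk on a finite binary tree leaves the root at linear speed, although trees have Markov type $2$.

In Section~\ref{sec:analytic} we enforce the pointwise hypothesis by adding killing at the states where it fails. Brouwer's theorem selects the killing, and an entropy comparison shows that it is dominated by the Dirichlet form. In Section~\ref{sec:prob} we regard the added killing as a sequence of marks on the original trajectory. The annulus argument controls the motion between marks, and the form bound controls the number of marks. The outcome is a good-$\lambda$ inequality. We integrate it by the method of Burkholder and Gundy \cite{bg70}, which was applied to martingales in \cite{dlp13} and, in an exponential form, in \cite{hit90}. Section~\ref{sec:edge} proves Theorem~\ref{thm:edge}.

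\section{Pointwise Near-Diagonal Bounds via Analytic Methods}\label{sec:analytic}

We first restate \eqref{eq:nl} as an averaged bound for resolvents. Since it holds for all networks, we may apply it to reweighted networks and obtain a localized version. This localized bound then estimates the killing that is needed to make the lower bound hold at every state.

\subsection{Networks and resolvents}

A \emph{network in $X$} consists of a finite set $\Omega$, a map $f:\Omega\to X$, and symmetric conductances $w:\Omega\times\Omega\to[0,\infty)$, with loops allowed. We write $d(x,y)$ for $d(f(x),f(y))$, and set $w(x)=\sum_yw(x,y)$ and
\[
Lu(x)=\sum_yw(x,y)\big(u(x)-u(y)\big),\qquad
\cE(u)=\langle u,Lu\rangle=\frac12\sum_{x,y}w(x,y)\big(u(x)-u(y)\big)^2 .
\]
Inner products refer to counting measure. For a function $u$ on $\Omega$, let $[u]$ be the diagonal matrix with entries $u(x)$, and let $u(\Omega)=\sum_xu(x)$.

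A \emph{mass} is a function $m:\Omega\to(0,\infty)$. When at $x$, the \emph{$(w,m)$-walk} moves to $y$ with probability $w(x,y)/(w(x)+m(x))$ and stops with probability $m(x)/(w(x)+m(x))$. Put $G_m=(L+[m])^{-1}$. This matrix is symmetric, and $G_mm=\one$. By the Neumann series, the walk from $x$ makes on average $G_m(x,y)(w(y)+m(y))$ visits to $y$. In particular $G_m(x,y)\ge0$, and the walk stops at $y$ with probability $G_m(x,y)m(y)$. It also follows that
\begin{equation}\label{eq:visits}
\sum_xm(x)\,\E_x[\text{number of visits to }y]=w(y)+m(y).
\end{equation}

Given $r>0$, let
\[
h_m(x)=\sum_{y:\,d(x,y)\le r}G_m(x,y)m(y)
\]
be the probability of stopping within distance $r$ of the starting point $x$. Call $m$ \emph{admissible} if
\[
m(x)\ge\Big(\frac Kr\Big)^p\sum_yw(x,y)\,d(x,y)^p\qquad\text{for all }x\in\Omega .
\]
For $0<\eta\le1$, consider the condition
\begin{equation}\tag{\ensuremath{RL_p}}\label{eq:rl}
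\sum_xm(x)h_m(x)\ge\eta\,m(\Omega)\quad\text{for all networks in $X$, all $r>0$, and all admissible $m$.}
\end{equation}

\begin{lemma}\label{lem:resolvent}
Condition \eqref{eq:nl} implies \eqref{eq:rl} with the same $K$ and with $\eta=\delta/2$.
\end{lemma}

\begin{proof}
For any real $n>0$ with $n\ge\max_xw(x)/m(x)$, the matrix $P=I-[nm]^{-1}L$ is stochastic and reversible with respect to $m/m(\Omega)$. Moreover,
\begin{equation}\label{eq:series}
G_m[m]=\big(I+n(I-P)\big)^{-1}=\sum_{t\ge0}\frac1{n+1}\Big(\frac n{n+1}\Big)^tP^t .
\end{equation}
Take $n$ to be an integer. By admissibility, the stationary chain with matrix $P$ has $b^p\le(r/K)^p/n$. Hence \eqref{eq:nl} gives $\PP(d(Y_0,Y_t)\le r)\ge\delta$ for $0\le t\le n$. These values of $t$ carry total weight $1-(n/(n+1))^{n+1}\ge1/2$ in \eqref{eq:series}.
\end{proof}

For the rest of this section and in Section~\ref{sec:prob}, we assume only \eqref{eq:rl}.

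\subsection{A localization principle from entropy}

The next lemma uses a principle familiar from the work of Donsker and Varadhan \cite{dv75}: tilting a reversible chain toward the density $\varphi^2$ costs an entropy of order $\cE(\varphi)$.

\begin{lemma}\label{lem:local}
If $m$ is admissible, then every $\varphi:\Omega\to\mathbb R$ satisfies
\[
\eta\sum_xm(x)\varphi(x)^2\le2\sum_xm(x)h_m(x)\varphi(x)^2+8\cE(\varphi).
\]
\end{lemma}

\begin{proof}
Since $\cE(|\varphi|+\varepsilon)\le\cE(\varphi)$, we may assume that $\varphi>0$. Put
\[
w'(x,y)=w(x,y)\min\{\varphi(x),\varphi(y)\}^2,\qquad m'=m\varphi^2 .
\]
Then $m'$ is admissible for $w'$. Let $\mu$ and $\mu'$ be the measures on finite paths obtained by starting the $(w,m)$-walk and the $(w',m')$-walk, respectively, from the same initial measure $m'$. They have the same total mass and the same null sets.

Fix $x$. The outcomes of one step from $x$ are indexed by $\Omega\cup\{\mathrm{stop}\}$. For the two walks, their probabilities are proportional to the vectors
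\[
\alpha=\big(\varphi(x)^2w(x,\cdot),\,m'(x)\big),\qquad
\alpha'=\big(w'(x,\cdot),\,m'(x)\big).
\]
Write $|\alpha|$ and $|\alpha'|$ for the sums of the entries, and $H_x$ for the relative entropy of $\alpha'/|\alpha'|$ with respect to $\alpha/|\alpha|$. Omitting the zero entries and using $1-1/u\le\log u\le u-1$, we get
\begin{align*}
|\alpha'|H_x
&=\sum_i\alpha_i'\log\frac{\alpha_i'}{\alpha_i}-|\alpha'|\log\frac{|\alpha'|}{|\alpha|}
\le\sum_i\Big(\alpha_i'\log\frac{\alpha_i'}{\alpha_i}-\alpha_i'+\alpha_i\Big)
\le\sum_i\frac{(\alpha_i'-\alpha_i)^2}{\alpha_i}\\
&=\sum_yw(x,y)\frac{\big(\varphi(x)^2-\varphi(y)^2\big)_+^2}{\varphi(x)^2}
\le4\sum_yw(x,y)\big(\varphi(x)-\varphi(y)\big)_+^2 .
\end{align*}
For a path $\gamma$, the quantity $\log(\mu'(\gamma)/\mu(\gamma))$ is the sum of the one-step log-likelihood ratios. These ratios are bounded, and the number of steps is integrable. By \eqref{eq:visits}, the $\mu'$-integral of the number of visits to $x$ is $w'(x)+m'(x)=|\alpha'|$. Therefore
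\[
\sum_\gamma\mu'(\gamma)\log\frac{\mu'(\gamma)}{\mu(\gamma)}
=\sum_x\big(w'(x)+m'(x)\big)H_x\le4\cE(\varphi).
\]
Since $\log u\ge2(1-u^{-1/2})$ and the total masses agree, the left side is at least $\sum_\gamma\big(\sqrt{\mu'(\gamma)}-\sqrt{\mu(\gamma)}\big)^2$. Hence every set $F$ of paths satisfies
\[
\mu'(F)\le2\mu(F)+2\sum_\gamma\Big(\sqrt{\mu'(\gamma)}-\sqrt{\mu(\gamma)}\Big)^2\le2\mu(F)+8\cE(\varphi).
\]
Let $F$ consist of the paths whose endpoints are at distance at most $r$. Then $\mu(F)=\sum mh_m\varphi^2$, while $\mu'(F)\ge\eta\sum m\varphi^2$ by \eqref{eq:rl} for $(w',m')$.
\end{proof}

\subsection{The choice of the killing}

\begin{proposition}\label{prop:killing}
For every network, every $r>0$, and every admissible mass $m$, there is $\nu:\Omega\to[0,\infty)$ such that
\begin{equation}\label{eq:pointwise}
h_{m+\nu}(x)\ge\eta/4\qquad\text{for all }x\in\Omega,
\end{equation}
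and, in the sense of quadratic forms,
\begin{equation}\label{eq:form}
[\nu]\le\frac{16}\eta\,\big(L+[m]\big).
\end{equation}
\end{proposition}

\begin{proof}
On the compact convex set $\prod_x[0,w(x)]$, let $\Phi(\nu)(x)$ be the point of $[0,w(x)]$ nearest to
\[
\nu(x)+\eta/4-h_{m+\nu}(x).
\]
The map $\Phi$ is continuous, so it has a fixed point $\nu$ by Brouwer's theorem.

Suppose that $h_{m+\nu}(x)<\eta/4$. Then the fixed point equation forces $\nu(x)=w(x)$. In that case the $(w,m+\nu)$-walk from $x$ stops at once with probability at least $1/2$, a contradiction. This proves \eqref{eq:pointwise}.

If $h_{m+\nu}(x)>\eta/4$, the fixed point equation forces $\nu(x)=0$. Thus $\nu h_{m+\nu}=\eta\nu/4$, and so
\[
(m+\nu)h_{m+\nu}\le m+\eta\nu/4 .
\]
The mass $m+\nu$ is admissible. Lemma~\ref{lem:local} gives
\[
\eta\sum\nu\varphi^2\le2\sum m\varphi^2+\frac\eta2\sum\nu\varphi^2+8\cE(\varphi)
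\]
for every $\varphi$, and \eqref{eq:form} follows.
\end{proof}

\section{Maximal Inequalities via Probabilistic Methods}\label{sec:prob}

With \eqref{eq:pointwise} available, the annulus argument bounds the diameter of a killed walk. We cut a given chain into such walks and count the pieces by means of \eqref{eq:form}. This gives a good-$\lambda$ inequality at a geometric time, from which we pass to a fixed time.

\subsection{Crossing disjoint annuli}

The following lemma is a discrete form of the argument of Li and Sun \cite[Lemmas~2.2 and~3.1]{ls26}. Bounded steps take the place of continuous paths. Put $N=\lceil16/\eta\rceil$.

\begin{lemma}\label{lem:annuli}
Suppose that $w(x,y)=0$ whenever $d(x,y)>r$, and let $m$ be a mass with $h_m\ge\eta/4$ on $\Omega$. Then the diameter $\rho$ of the path of the $(w,m)$-walk satisfies
\[
\E_x\,2^{\rho/(6Nr)}\le3\qquad\text{for all }x\in\Omega .
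\]
\end{lemma}

\begin{proof}
For $1\le j\le N$, let
\begin{align*}
A_j&=\{y:(3j-4)r<d(x,y)\le(3j-1)r\},\\
B_j&=\{y:(3j-3)r<d(x,y)\le(3j-2)r\}.
\end{align*}
The sets $A_j$ are disjoint, and $A_j$ contains every state within distance $r$ of $B_j$. By the strong Markov property at the first visit to $B_j$,
\[
\PP_x(\text{the walk stops in }A_j)\ge\frac\eta4\,\PP_x(\text{the walk visits }B_j).
\]
Let $\sigma$ be the first time at which the distance from $x$ exceeds $(3N-3)r$, with $\sigma=\infty$ if this never happens. On $\{\sigma<\infty\}$ the walk visits every $B_j$, because its steps have length at most $r$. Summing over $j$ gives $\PP_x(\sigma<\infty)\le4/(\eta N)\le1/4$.

Let $\rho_0$ be the largest distance of the walk from its starting point. At time $\sigma$ this distance is at most $3Nr$. The strong Markov property at $\sigma$ and induction on $k$ therefore give
\[
\max_x\PP_x(\rho_0>3Nrk)\le4^{-k},\qquad k\ge0.
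\]
Since $\rho\le2\rho_0$, we conclude that
\[
\E_x\,2^{\rho/(6Nr)}\le\E_x\,2^{\lceil\rho_0/(3Nr)\rceil}
=1+\sum_{k\ge0}2^k\,\PP_x(\rho_0>3Nrk)\le3. \qedhere
\]
\end{proof}

\subsection{An exponential good-\texorpdfstring{$\lambda$}{lambda} inequality}

\begin{proposition}\label{prop:good}
There are $C,c>0$, depending only on $\eta$, with the following property. Let $Y$ be a chain in $X$, let $\lambda>0$, and let $T$ be an independent time with $\PP(T\ge n)=(1+\lambda)^{-n}$ for $n=0,1,\dots$. Then, for all $R\ge r>0$,
\begin{equation}\label{eq:good}
\E\Big[e^{-(KS_T/r)^p}\,\one_{\{J_T\le r,\ D_T>5R\}}\Big]\le Ce^{-cR/r}\,\PP(D_T>R).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: marking the trajectory.} Let $P$ and $\pi$ be the transition matrix and the stationary law of $Z$. Define
\[
\theta(x,y)=\one_{\{d(x,y)\le r\}}\,e^{-(Kd(x,y)/r)^p},\qquad
w(x,y)=\pi(x)P(x,y)\theta(x,y),
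\]
and
\[
m(x)=\lambda\pi(x)+\sum_y\pi(x)P(x,y)\big(1-\theta(x,y)\big).
\]
The function $w$ is symmetric by reversibility, and $w(x)+m(x)=(1+\lambda)\pi(x)$. Since $1-\theta\ge\theta\cdot(Kd/r)^p$, the mass $m$ is admissible. Let $\nu$ be given by Proposition~\ref{prop:killing}.

Consider the following process, started from $\pi$. At $x$ it chooses one of the actions below, with probability equal to the listed weight divided by $w(x)+m(x)+\nu(x)$:
\begin{center}
\begin{tabular}{ll}
a \emph{good step} to $y$, & weight $w(x,y)$;\\
a \emph{bad step} to $y$, & weight $\pi(x)P(x,y)-w(x,y)$;\\
a \emph{mark}, after which it is still at $x$, & weight $\nu(x)$;\\
the \emph{end} of the process, & weight $\lambda\pi(x)$.
\end{tabular}
\end{center}
If we erase the marks and forget which steps are good, we obtain a path with the law of $(Z_0,\dots,Z_T)$. We identify the two. Let $\cG$ be the event that no step is bad. Given the path, $\cG$ has probability $\prod_{s=1}^T\theta(Z_{s-1},Z_s)$. Hence the left side of \eqref{eq:good} equals $\PP(\cG,\,D_T>5R)$.

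Call marks, bad steps, and the end \emph{interruptions}. From any state, the run of good steps before the next interruption is a $(w,m+\nu)$-walk. By \eqref{eq:pointwise}, Lemma~\ref{lem:annuli} applies to each such run.

\smallskip
\emph{Step 2: counting marks.} For $U\subset\Omega$, let $\xi_U$ be the number of marks made at states of $U$. Put $\beta=16/(16+\eta)$. We claim that, for every integer $n\ge0$,
\begin{equation}\label{eq:marks}
\PP(\cG,\ \xi_U>n)\le\frac{\beta^n}{1-\beta}\,\PP(Z_s\in U\text{ for some }s\le T).
\end{equation}
Write $\nu_U=\nu\one_U$ and $G=G_{m+\nu_U}$, and erase the marks outside $U$. The run before the next remaining interruption is then a $(w,m+\nu_U)$-walk. Starting from $x$, this interruption is a mark at $y$ with probability $G(x,y)\nu_U(y)$, and it is the end with probability $\lambda(G\pi)(x)$. Thus, for $j\ge1$,
\[
\PP(\cG,\ \xi_U=j)=\lambda\big\langle\pi,(G[\nu_U])^jG\pi\big\rangle=\lambda\langle v,B^{j-1}v\rangle,
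\]
where
\[
v=[\nu_U]^{1/2}G\pi,\qquad B=[\nu_U]^{1/2}G[\nu_U]^{1/2}.
\]
By \eqref{eq:form}, we have $[\nu_U]\le\beta\,(L+[m]+[\nu_U])=\beta G^{-1}$ as quadratic forms. It follows that $\|B\|=\|G^{1/2}[\nu_U]G^{1/2}\|\le\beta$. Consequently,
\[
\PP(\cG,\ \xi_U=j)\le\beta^{j-1}\lambda\langle v,v\rangle=\beta^{j-1}\,\PP(\cG,\ \xi_U=1).
\]
A path with a mark in $U$ visits $U$. Summing over $j>n$ proves \eqref{eq:marks}.

\smallskip
\emph{Step 3: splitting the path.} Fix $0<\varepsilon\le1$ and an integer $n\ge0$, and take
\[
U=\{x\in\Omega:\PP(D_T>R\mid Z_0=x)>\varepsilon\}.
\]
The time $T$ is memoryless, so the strong Markov property at the first visit to $U$ gives
\begin{equation}\label{eq:hit}
\PP(Z_s\in U\text{ for some }s\le T)\le\varepsilon^{-1}\,\PP(D_T>R).
\end{equation}
On $\{D_T>R\}$, let $\sigma$ be the first $s$ with $D_s>R$. Let $\tau$ be the first $s\in[\sigma,T]$ with $Z_s\notin U$, and put $\tau=T+1$ if there is none. Set
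\[
D'=\diam\{Y_s:\sigma\le s<\tau\},\qquad D''=\diam\{Y_s:\tau\le s\le T\},
\]
where the empty set has diameter $0$. On $\cG$ all steps have length at most $r\le R$, and $D_{\sigma-1}\le R$. Hence $D_T\le3R+D'+D''$. So on $\cG\cap\{D_T>5R\}$ we have $D'>R$ or $D''>R$.

If $D''>R$, then $\tau\le T$ and $Z_\tau\notin U$. The strong Markov property at $\tau$ yields
\begin{equation}\label{eq:last}
\PP(D_T>R,\ D''>R)\le\varepsilon\,\PP(D_T>R).
\end{equation}

To estimate $D'$, restart the marked process when it completes its $\sigma$th step. Let $\rho_1,\rho_2,\dots$ be the diameters of its successive runs between interruptions, with $\rho_i=0$ after the end. On $\cG$, every interruption between the arrivals at $Z_\sigma$ and at $Z_{\tau-1}$ is a mark in $U$, and a mark does not move the process. Therefore $D'\le\rho_1+\dots+\rho_{n+1}$ on $\cG\cap\{\xi_U\le n\}$. By Lemma~\ref{lem:annuli} and the strong Markov property, the conditional expectation of $2^{(\rho_1+\dots+\rho_{n+1})/(6Nr)}$, given the history up to the restart, is at most $3^{n+1}$. Thus
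\begin{equation}\label{eq:middle}
\PP(\cG,\ \xi_U\le n,\ D_T>R,\ D'>R)\le3^{n+1}\,2^{-R/(6Nr)}\,\PP(D_T>R).
\end{equation}

Combining \eqref{eq:marks}--\eqref{eq:middle}, we obtain
\[
\PP(\cG,\ D_T>5R)\le\Big(\varepsilon+\frac{\beta^n}{\varepsilon(1-\beta)}+3^{n+1}2^{-R/(6Nr)}\Big)\PP(D_T>R).
\]
Choose $n=\lfloor R/(12Nr)\rfloor$ and $\varepsilon=\beta^{n/2}$. The factor in parentheses is then at most
\[
\frac{2\beta^{n/2}}{1-\beta}+3\Big(\frac34\Big)^n\le Ce^{-cR/r},
\]
where $C$ and $c$ depend only on $\eta$.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:resolvent}, it is enough to derive \eqref{eq:bdg} from \eqref{eq:rl}, with a constant depending only on $\eta$. With $C,c$ as in Proposition~\ref{prop:good}, choose $a=a(\eta)\ge1$ such that
\[
Ce^{q-caq}\le\tfrac12\,5^{-q}\qquad\text{for all }q\ge1 .
\]
Fix $q$ and $t$. Take $\lambda=e^{q/t}-1$, so that $\PP(T\ge n)=e^{-qn/t}$, and put
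\[
V=\max\big\{Kq^{1-1/p}S_T,\ qJ_T\big\}.
\]
Given $R>0$, let $r=R/(aq)$. On $\{aV\le R\}$ we have $J_T\le r$ and $(KS_T/r)^p\le q$. Proposition~\ref{prop:good} therefore gives
\[
\PP(D_T>5R)\le\tfrac12\,5^{-q}\,\PP(D_T>R)+\PP(aV>R).
\]
Integrating against $qR^{q-1}\,\mathrm dR$, we find
\[
5^{-q}\,\E D_T^q\le\tfrac12\,5^{-q}\,\E D_T^q+a^q\,\E V^q .
\]
Since $\Omega$ is finite, $D_T$ is bounded. Hence $\|D_T\|_q\le10a\|V\|_q$.

It remains to replace $T$ by $t$. By independence, $\E D_T^q\ge\PP(T\ge t)\,\E D_t^q$, so $\|D_t\|_q\le e\|D_T\|_q$. Next, $S_{kt}$ is at most a sum of $k$ variables with the law of $S_t$, by stationarity. It follows that
\[
\|S_T\|_q\le\sum_{k\ge1}\big\|S_{kt}\one_{\{(k-1)t<T\le kt\}}\big\|_q
\le\sum_{k\ge1}ke^{-(k-1)}\|S_t\|_q\le3\|S_t\|_q .
\]
In the same way, $\|J_T\|_q\le3\|J_t\|_q$. This proves \eqref{eq:bdg} with the constant $30ea$.

Finally, take $q=p$. Since $J_t\le S_t$, $K\ge1$, and $\E S_t^p=t\,\E\Delta_1^p$, we get
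\[
\|D_t\|_p\le60ea\,pK\,t^{1/p}\|\Delta_1\|_p,
\]
which implies \eqref{eq:mmt}. Under \eqref{eq:wmt} we may take $\delta=1/2$ after doubling $K$, and then $a$ is universal.
\end{proof}

\section{Edge Markov Type via Network Reduction}\label{sec:edge}

Let $X$ be a connected graph of edge Markov type $2$ with constant $M$. We may assume that $X$ has at least one edge. Since Section~\ref{sec:prob} uses only \eqref{eq:rl}, our task is to verify that condition for $p=2$. We first treat networks whose edges have length at most one, and then reduce a general network to such a network.

\subsection{Networks with short edges}

\begin{lemma}\label{lem:short}
Suppose that $w(x,y)=0$ whenever $d(x,y)>1$. Let $n>0$, and let $m$ be a mass with $m(x)\ge2w(x)/n$ for all $x$. Then, for $r>2$,
\[
\sum_xm(x)\big(1-h_m(x)\big)\le\frac{4M^2n}{(r-2)^2}\,m(\Omega).
\]
\end{lemma}

\begin{proof}
The matrix $Q=I-2[nm]^{-1}L$ is stochastic and reversible with respect to $\pi=m/m(\Omega)$. The matrix in \eqref{eq:series} is $P=(I+Q)/2$. We simulate $P$ by a chain that crosses an edge at every step.

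On $\widehat\Omega=\Omega\times\{0,1\}$, let $\widehat Q((x,i),(y,j))$ equal $Q(x,y)$ if $j-i\equiv d(x,y)\pmod2$, and $0$ otherwise. This stochastic matrix is reversible with respect to $\widehat\pi(x,i)=\pi(x)/2$. Let $g(x,0)=f(x)$, and let $g(x,1)$ be a neighbor of $f(x)$.

If $\widehat Q(u,v)>0$, then $g(u)$ and $g(v)$ have a common neighbor. Indeed, up to symmetry there are three cases. If $u=(x,0)$ and $v=(y,0)$, then $f(x)=f(y)$, and any neighbor of this vertex will do. If $u=(x,1)$ and $v=(y,1)$, take $f(x)=f(y)$. If $u=(x,0)$ and $v=(y,1)$, then $d(x,y)=1$, and we take $f(y)$.

For every unordered pair $\{u,v\}$ with $\widehat Q(u,v)>0$, allowing $u=v$, add a new state and map it to such a common neighbor. From $u$, move to $\{u,v\}$ with probability $\widehat Q(u,v)$. From $\{u,v\}$, move to a uniformly chosen element of it. This is the random walk on the bipartite graph in which $u$ and $\{u,v\}$ are joined with conductance $\widehat\pi(u)\widehat Q(u,v)$. It is reversible, and its stationary law restricts to $\widehat\pi/2$ on $\widehat\Omega$. Its two-step matrix on $\widehat\Omega$ is $(I+\widehat Q)/2$, which projects to $P$. Every step crosses an edge of $X$.

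Apply the edge Markov type inequality at time $2t$, and condition on starting in $\widehat\Omega$. Since $d(g(x,i),f(x))\le1$, the stationary chain $Y$ with matrix $P$ satisfies
\[
\PP\big(d(Y_0,Y_t)>r\big)\le\frac{4M^2t}{(r-2)^2}.
\]
Now average over $t$ with the weights in \eqref{eq:series}, whose mean is $n$.
\end{proof}

The next lemma uses the series and star--mesh rules for electrical networks; see \cite[Chapter~2]{lp16} for background.

\begin{lemma}\label{lem:reduce}
Let $(\Omega,f,w)$ be a network in $X$ with a mass $m$. There is a network $(\Omega',f',w')$ in $X$, with $\Omega\subset\Omega'$ and $f'|_\Omega=f$, that has the following properties. Its edges have length at most one, each of its vertices is connected to $\Omega$, and
\begin{equation}\label{eq:total}
\sum_{z\in\Omega'}w'(z)\le2m(\Omega)+6\sum_{x,y\in\Omega}w(x,y)\,d(x,y)^2 .
\end{equation}
Moreover, let $m_0=2m$ on $\Omega$ and $m_0=0$ on $\Omega'\setminus\Omega$. If $k\ge0$ and $m'=m_0+k$ is a mass on $\Omega'$, then for every $r>0$,
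\begin{equation}\label{eq:compare}
\sum_{\Omega}m\,(1-h_m)\le\sum_{\Omega'}m'\,(1-h'_{m'})+k(\Omega'),
\end{equation}
where $h'$ is computed in the new network.
\end{lemma}

\begin{proof}
Take a copy $x^\circ$ of each $x\in\Omega$, map it to $f(x)$, and join it to $x$ with conductance $2m(x)$. Consider an unordered pair of distinct states with $w(x,y)>0$, and let $\ell=d(x,y)$. If $\ell=0$, join $x^\circ$ to $y^\circ$ with conductance $w(x,y)$. If $\ell\ge1$, join them by a path of $\ell+2$ edges, each of conductance $(\ell+2)w(x,y)$. Map its $\ell+1$ new interior vertices, in order, onto a geodesic from $f(x)$ to $f(y)$. All edges now have length at most one, and all edges at the vertices $x^\circ$ have length zero.

Next delete the vertices $x^\circ$ one at a time. When a vertex $z$ is deleted, add the conductance $\omega(u,z)\omega(z,v)/\omega(z)$ between any two distinct neighbors $u,v$ of $z$, where $\omega$ denotes the current conductances. This creates only edges of length zero. It preserves connectivity among the remaining vertices and does not increase the total conductance at any of them. Call the resulting network $(\Omega',f',w')$. Since $2(\ell+1)(\ell+2)\le12\ell^2$ for $\ell\ge1$, it satisfies \eqref{eq:total}.

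Each deletion amounts to minimizing the energy over the value at the deleted vertex. Likewise, minimizing over the interior of a path of $j$ edges of conductance $j\omega$ leaves one edge of conductance $\omega$. Hence, for every $\psi:\Omega\to\mathbb R$,
\[
\min_{u:\Omega'\to\mathbb R}\Big(\cE'(u)+\sum_\Omega2m\,(u-\psi)^2\Big)
=\min_{u:\Omega\to\mathbb R}\Big(\cE(u)+\sum_\Omega m\,(u-\psi)^2\Big).
\]
The right side is the quadratic form in $\psi$ with matrix $[m]-[m]G_m[m]$. The left side has the same expression with $m_0$ and $G_0=(L'+[m_0])^{-1}$. This inverse exists because every vertex is connected to $\Omega$. Its entries are nonnegative, since it is the limit of $(L'+[m_0+\varepsilon])^{-1}$ as $\varepsilon\downarrow0$. Comparing off-diagonal coefficients gives
\begin{equation}\label{eq:offdiag}
m(x)G_m(x,y)m(y)=m_0(x)G_0(x,y)m_0(y),\qquad x,y\in\Omega,\quad x\ne y .
\end{equation}

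Let $G'=(L'+[m'])^{-1}$. Then $G_0=G'+G_0[k]G'$, and both terms have nonnegative entries. Insert this in \eqref{eq:offdiag} and sum over the pairs with $d(x,y)>r$. The left side becomes $\sum_\Omega m(1-h_m)$. The term $G'$ contributes at most $\sum_{\Omega'}m'(1-h'_{m'})$, as $m_0\le m'$. The other term contributes at most $\langle G_0m_0,[k]G'm_0\rangle\le k(\Omega')$, because $G_0m_0=\one$ and $G'm_0\le\one$. This proves \eqref{eq:compare}.
\end{proof}

\subsection{Proof of the result for graphs}

\begin{proof}[Proof of Theorem~\ref{thm:edge}]
We verify \eqref{eq:rl} with $p=2$, $K=100M$, and $\eta=1/2$. Let $m$ be admissible, so that
\[
\sum_{x,y}w(x,y)\,d(x,y)^2\le(r/K)^2\,m(\Omega).
\]
We must show that $\sum m(1-h_m)\le m(\Omega)/2$.

Suppose first that $r\le K$. By \eqref{eq:visits}, the number of steps from $x$ to $y$ has integral $w(x,y)$ for the walk started from the measure $m$. Distances in $X$ are integers, so the triangle inequality gives
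\[
r\sum m(1-h_m)\le\sum_{x,y}w(x,y)\,d(x,y)\le\sum_{x,y}w(x,y)\,d(x,y)^2\le(r/K)^2\,m(\Omega).
\]
Thus $\sum m(1-h_m)\le m(\Omega)/K\le m(\Omega)/2$.

Suppose now that $r>K$, and take the network of Lemma~\ref{lem:reduce}. By \eqref{eq:total}, we have $\sum_zw'(z)\le8(r/K)^2m(\Omega)$. Put
\[
n=64(r/K)^2,\qquad k(z)=2w'(z)/n,\qquad m'=m_0+k .
\]
Then $m'$ is positive on $\Omega'$, $k(\Omega')\le m(\Omega)/4$, and $m'(\Omega')\le9m(\Omega)/4$. Since $r-2\ge r/2$, Lemma~\ref{lem:short} and \eqref{eq:compare} yield
\[
\sum m(1-h_m)\le\frac{16M^2n}{r^2}\cdot\frac94\,m(\Omega)+\frac{m(\Omega)}4
=\Big(\frac{2304M^2}{K^2}+\frac14\Big)m(\Omega)\le\frac{m(\Omega)}2 .
\]

Hence \eqref{eq:rl} holds. The proof of Theorem~\ref{thm:main} now gives maximal Markov type $2$ with a constant that is a universal multiple of $M$.
\end{proof}

\end{document}
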